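\documentclass[a4paper,11pt]{amsart}

\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}{Conjecture}
\newtheorem{claim}{Claim}[theorem]

\newtheorem{innercustomthm}{Theorem}
\newenvironment{customthm}[1]
  {\renewcommand\theinnercustomthm{#1}\innercustomthm}
  {\endinnercustomthm}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\overline{\mathcal{N}}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
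\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Normalised Nash transformations do not resolve threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Spivakovsky proved in 1990 that every complex surface is resolved by finitely many normalised Nash transformations. Castillo, Duarte, Leyton-\'Alvarez and Liendo recently showed that this fails in dimensions four and higher. We settle the remaining dimension. Over any algebraically closed field of characteristic different from $2$ and $3$, we construct a normal affine threefold all of whose iterated normalised Nash transformations are singular. Over $\C$, none of them is even a topological manifold. Consequently, the normalised Nash--Semple conjecture holds for complex varieties of dimension $d$ if and only if $d\leq 2$. We also prove that, in every dimension $d\geq 3$, it fails for a complex hypersurface with a single singular point.
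\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X\subset \mathbb{A}^n$ be a variety of pure dimension $d$ over an algebraically closed field $\kk$. The {\bf Nash transformation} $\mathcal{N}(X)\subset X\times Gr(d,n)$ is the closure of the set of pairs $(x,T_xX)$, where $x$ is a smooth point of $X$. It is independent of the embedding, so it is defined for every variety. Its normalisation $\NN(X)$ is the {\bf normalised Nash transformation}. We put $\NN^{\,0}(X)=X$ and $\NN^{\,r+1}(X)=\NN(\NN^{\,r}(X))$.

In characteristic zero, the Theorem of Nobile \cite{Nobile} says that $\mathcal{N}(X)\to X$ is an isomorphism only when $X$ is smooth. Sampaio \cite{Sampaio} obtained real and bi-Lipschitz versions of this theorem. These results show that the transformation does change a singular variety. Semple \cite{Semple} and Nash (see \cite{Spivakovsky}) asked whether it eventually removes the singularities. We study the normalised form of their question.

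\begin{conjecture}\label{conj}
For every variety $X$ there is $r\geq 0$ such that $\NN^{\,r}(X)$ is smooth.
\end{conjecture}

For curves, normalisation suffices. For complex surfaces, Hironaka \cite{Hironaka} reduced the conjecture to sandwiched singularities, which are rational, and Spivakovsky \cite{Spivakovsky} completed the proof. In the other direction, Castillo, Duarte, Leyton-\'Alvarez and Liendo \cite{CDLL4} found toric counterexamples in all dimensions $d\geq 4$ and in all characteristics (see also \cite{LPR}). The same authors found toric hypersurfaces among the counterexamples in those dimensions \cite{CDLLcomp}. They also found a non-normal toric threefold that is not resolved by Nash transformations \emph{without} normalisation \cite{CDLL3}.

These results left Conjecture \ref{conj} open in dimension three, and there the evidence was in its favour. After the first experiments in \cite{ALPPT}, millions of toric threefolds were tested in \cite{CDLLcomp}, and all of them were resolved. So the remaining question was: {\it do normalised Nash transformations resolve threefolds?}

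In this article, we show that they do not.

\begin{customthm}{\ref{thm:main}}
Let $\kk$ be an algebraically closed field of characteristic different from $2$ and $3$. There is a normal affine threefold $X$ over $\kk$ such that $\NN^{\,r}(X)$ is singular for every $r\geq 0$.
\end{customthm}

The threefold $X$ is a cyclic cover of the quadric cone in $\mathbb{A}^4$, and it has an action of a two-dimensional torus. Together with Spivakovsky's theorem, it determines the dimensions in which Conjecture \ref{conj} holds over $\C$ (see Corollary \ref{cor:dim}).

One may hope for a weaker conclusion. For instance, in the spirit of \cite{Sampaio}, the process might end in a Lipschitz manifold. It might also lead to rational singularities, as it does for surfaces. Both fail (see Proposition \ref{prop:top}), even when one starts from an isolated hypersurface singularity.

\begin{customthm}{\ref{thm:hyp}}
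For every $d\geq 3$ there is an algebraic hypersurface $X\subset\C^{d+1}$ with exactly one singular point and with the following property. For every $r\geq 1$, the variety $\NN^{\,r}(X)$ has a point that is not a rational singularity and near which it is not a topological manifold.
\end{customthm}

Let us describe the proof of Theorem \ref{thm:main}. A chart of $\NN(\Spec A)$ is obtained by choosing three coordinates in $A$, adjoining all partial derivatives and normalising. We start from the normalisation of $\kk[y,z,yU,zU]$ in a cyclic extension of $\kk(y,z,U)$. This extension is branched along many planes $\ell(y,z)=0$, chosen so that very few functions have small weight for a certain grading. We then perform four transformations, with coordinates $(y,z,x_1),\dots,(y,z,x_4)$, where the product $x_1x_2x_3x_4$ is a binary form $F(y,z)$. They produce the functions $Y=yU/F$ and $Z=zU/F$. For $U'=F/U$ we have
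$$
(Y,Z,YU',ZU')=(Y,Z,y,z),
$$
so the quadric cone has reappeared. A congruence for $\deg F$ makes the cyclic extension reappear as well.

The idea of looking for a self-reproducing chart comes from \cite{CDLL4}. Here, however, we never compute the charts. We trap each of them between two explicit rings, and we show that these bounds repeat with period four. No computer calculation is involved.

\section{Preliminaries}

\subsection{Charts of the Nash transformation}

The following description is standard.

\begin{lemma}\label{lem:chart}
Let $A$ be a finitely generated $\kk$-domain with fraction field $K$, and let $x_1,\dots,x_d\in A$ be a separating transcendence basis of $K$. Let $D$ be the algebra generated by $A$ and the derivatives $\partial g/\partial x_i$, $g\in A$. Then $\Spec D$ is an open subset of $\mathcal{N}(\Spec A)$, and its normalisation is an open subset of $\NN(\Spec A)$.
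\end{lemma}
\begin{proof}
Embed $\Spec A$ by generators $x_1,\dots,x_d,g_1,\dots,g_l$. The $d$-planes that project isomorphically onto the first $d$ coordinates form an affine open subset of the Grassmannian. The affine coordinates of a general tangent plane are the $\partial g_j/\partial x_i$. Hence the corresponding open subset of $\mathcal{N}(\Spec A)$ has coordinate ring $A[\partial g_j/\partial x_i]$, which equals $D$ by the chain rule.
\end{proof}

The construction $\NN$ commutes with \'etale base change, in particular with open immersions, and with products by affine spaces.

\subsection{Perturbations of hypersurfaces}

The next lemma is an application of Hensel's lemma in the manner of Tougeron \cite{Tougeron}. It is used only for Theorem \ref{thm:hyp}.

\begin{lemma}\label{lem:perturb}
Let $V=\{\Phi=0\}\subset\C^{d+1}$, where $\Phi(x_1,\dots,x_d,v)$ is an irreducible polynomial with $\Phi_v\neq 0$. Put $p_i=-\Phi_{x_i}/\Phi_v$, $D=\C[V][p_1,\dots,p_d]$ and $\fa=(x_1,\dots,x_d,v)D$. Assume that $\fm=\fa+(p_1,\dots,p_d)$ is a proper ideal of $D$ and that $\fa^l\subset \Phi_vD$. Let $\Psi$ be a polynomial of order at least $2l+3$ at $0$ such that $\tilde\Phi=\Phi+\Psi$ is reduced. Then the $\fm$-adic completion $\widehat D$ is a quotient of the completed local ring of $\mathcal{N}(\{\tilde \Phi=0\})$ at some point.
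\end{lemma}
\begin{proof}
The element $\delta=\Phi_v$ is not a zero divisor in $\widehat D$. We have $\Psi\in\delta^2\fm^2$, and the partial derivatives of $\Psi$ lie in $\delta\fm^2$. Hence
$$
\tilde\Phi(x,v+\delta\zeta)=\delta^2\bigl(\psi_0+(1+\psi_1)\zeta+\zeta^2P(\zeta)\bigr),
$$
with $\psi_0,\psi_1\in\fm^2$ and $P\in D[\zeta]$. By Hensel's lemma, this vanishes for some $\zeta\in\fm^2\widehat D$. Put $\tilde v=v+\delta\zeta$. Then
$$
\tilde\Phi_v(x,\tilde v)\in\delta(1+\fm^2\widehat D),\qquad \tilde\Phi_{x_i}(x,\tilde v)\in\delta(-p_i+\fm^2\widehat D).
$$
So there are $\tilde p_i\equiv p_i$ modulo $\fm^2\widehat D$ with $\tilde\Phi_v\tilde p_i+\tilde\Phi_{x_i}=0$ at $(x,\tilde v)$.

The chart of $\mathcal{N}(\{\tilde\Phi=0\})$ given by the coordinates $x_i$ is defined by the saturation of the ideal $(\tilde\Phi,\ \tilde\Phi_vp_i+\tilde\Phi_{x_i})$ with respect to $\tilde\Phi_v$. Since $\tilde\Phi_v(x,\tilde v)$ is not a zero divisor, $(x,\tilde v,\tilde p)$ defines a homomorphism from the completed local ring of this chart at the origin to $\widehat D$. It is surjective, because $x_i,\tilde v,\tilde p_i$ generate $\fm/\fm^2$.
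\end{proof}

\subsection{Binary digits}

Throughout the paper, $\theta=1/20$, and $\langle t\rangle$ denotes the representative of $t\in\R$ modulo $\Z$ in the interval $[-\theta,1-\theta)$.

\begin{lemma}\label{lem:digits}
Let $m=2^L-1$ with $L\geq 2$, let $0<j<m$, and put $\sigma=\sum_{s=0}^{L-1}\langle 2^sj/m\rangle$. Then $\sigma=1$ if $j$ is a power of $2$, and $\sigma\geq 2$ otherwise.
\end{lemma}
\begin{proof}
Put $t_s=\langle 2^sj/m\rangle\neq 0$ for $s\in\Z/L\Z$. Suppose that all the $t_s$ are positive, as happens when $j$ is a power of $2$. Then the integers $mt_s$ are obtained from $j$ by rotating its $L$ binary digits. So $\sigma$ is the sum of the binary digits of $j$.

Suppose now that some $t_s$ is negative. If $-\theta/2\leq t_s<0$, then $t_{s+1}=2t_s$. If $t_s<-\theta/2$, then the next three terms are $1+2t_s$, $1+4t_s$ and $1+8t_s$, and they are positive. Thus each maximal run of negative terms has sum greater than $-2\theta$, and it is followed by three positive terms with sum at least $3-14\theta$. Therefore $\sigma>3-16\theta>2$.
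\end{proof}

\section{Main results}

From now on, $\kk$ is algebraically closed of characteristic $p\neq 2,3$, where $p=0$ is allowed.

\subsection{The numerical data}

Put $N=10^4$ and $\varepsilon=1/100$. Let
$$
(e_1,e_2,e_3)=(4,3,2),\qquad \rho_i=2^{e_i},\qquad b_i=\rho_i/2 .
$$
For pairwise coprime positive integers $L_i\equiv -1 \pmod{e_i}$, put
$$
m_i=2^{L_i}-1,\qquad c_i=\frac{m_i+b_i}{\rho_i-1},\qquad \beta_i=\frac{b_i}{m_i},\qquad \gamma_i=\frac{c_i}{m_i}=\frac{1+\beta_i}{\rho_i-1}.
$$
The $m_i$ are pairwise coprime. The $c_i$ are integers, because $2^{L_i}\equiv b_i$ modulo $\rho_i-1$. Put $\Delta=m_1m_2m_3$. We choose the $L_i$ so that
\begin{gather}
\beta_1\leq 1/N,\qquad \beta_2,\beta_3\leq \beta_1/(4N^4),\label{eq:beta}\\
\Delta\neq 0 \text{ in }\kk,\text{ and } 0,1,\beta_1,\beta_2,\beta_3\text{ are distinct in }\kk.\label{eq:char}
\end{gather}
Condition \eqref{eq:beta} holds when $L_1$ is large and $L_2,L_3$ are much larger. Condition \eqref{eq:char} is then automatic if $p=0$. If $p>0$, it follows from the congruences below.
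\begin{itemize}
\item If $p\neq 5,17$, take $L_i\equiv -1\pmod{12(p-1)}$. Then $\beta_i=-\rho_i$ in $\kk$.
\item If $p=5$, take $(L_1,L_2,L_3)\equiv(11,2,1)\pmod{12}$. Then $(\beta_1,\beta_2,\beta_3)=(4,3,2)$ in $\kk$.
\item If $p=17$, take $(L_1,L_2,L_3)\equiv(3,23,23)$ modulo $(8,24,24)$. Then $(\beta_1,\beta_2,\beta_3)=(6,9,13)$ in $\kk$.
\end{itemize}
By Dirichlet's theorem, these congruences have arbitrarily large pairwise coprime solutions.

We also put $\beta_0=\beta_4=\gamma_0=0$ and $\gamma_4=1$. Since $\gamma_1,\gamma_2,\gamma_3$ are close to $1/15$, $1/7$, $1/3$, we have
\begin{equation}\label{eq:gamma}
\gamma_n-\gamma_{n-1}\geq 1/15\quad (1\leq n\leq 4),\qquad \gamma_3<0.34 .
\end{equation}

Let $\kappa_i=2^{L_i-e_i}$, which is the inverse of $\rho_i$ modulo $m_i$. Choose an integer $T$ with
\begin{equation}\label{eq:T}
T\geq N^8\Delta,\qquad T\equiv(\rho_i-1)(1+\kappa_i)\pmod{m_i}\quad(i=1,2,3).
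\end{equation}
Define $\lambda\in(0,1)$ by $\lambda^{-1}=T+\lambda$, and put
$$
W_1=\lambda^{-1},\qquad \omega=W_1-1=T-1+\lambda,\qquad W_5=\lambda .
$$
For $i=1,2,3$, let $M_i$ be the integer such that
$$
W_{i+1}:=W_1-\beta_i\omega-\gamma_iT-M_i\in[N^{8-2i},N^{8-2i}+1).
$$
Then $M_i>0.65\,T$. Finally, let $S_n=N^{9-2n}$ for $1\leq n\leq 4$. These numbers separate the scales $W_n$:
\begin{equation}\label{eq:scales}
S_n\leq W_n/N,\qquad W_{n+1}\leq 2S_n/N .
\end{equation}

\subsection{The function field and its frames}

A {\bf form} is a homogeneous polynomial in two variables. Fix a square-free form $F$ of degree $T$.

\begin{definition}
A {\bf frame} of a field $K\supset\kk$ is a system of generators $(y,z,U,f_1,f_2,f_3)$ of $K$ over $\kk$ such that $y,z,U$ are algebraically independent and
\begin{equation}\label{eq:frame}
f_i^{m_i}=U^{b_i}F(y,z)^{c_i}\prod_{s=0}^{L_i-1}G_{i,s}(y,z)^{2^s}\qquad(i=1,2,3),
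\end{equation}
where the $G_{i,s}$ are forms of degree $M_i$ and $F\prod_{i,s}G_{i,s}$ is square-free.
\end{definition}

Choosing the $G_{i,s}$ and adjoining roots to $\kk(y,z,U)$, we obtain a field $K$ with a frame. We keep this field fixed. Forms are evaluated at $(y,z)$ unless other arguments are shown. We put $f_0=1$ and $f_4=F$.

For $a\in\PP^1$, let $\ell_a$ be a linear form vanishing at $a$. Let $H\subset K^*$ be the group generated by $\kk^*$, the $\ell_a$, $U$ and the $f_i$. Each $g\in H$ can be written as
\begin{equation}\label{eq:normal}
g=U^{l}f_1^{j_1}f_2^{j_2}f_3^{j_3}R,\qquad l\in\Z,\quad 0\leq j_i<m_i,
\end{equation}
where $R$ is a quotient of forms. We define homomorphisms $\beta,o_a\colon H\to\frac1\Delta\Z$ by
$$
g^\Delta=\mathrm{const}\cdot U^{\Delta\beta(g)}\prod_{a\in\PP^1}\ell_a^{\Delta o_a(g)},
$$
and we put
$$
q(g)=\sum_a o_a(g),\qquad w(g)=\beta(g)\omega+q(g).
$$
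We call $w(g)$ the {\bf weight} of $g$. Thus $w(y)=w(z)=1$ and $w(yU)=W_1$. For $0\leq j\leq 4$ we have
$$
\beta(f_j)=\beta_j,\qquad w(f_j)=W_1-W_{j+1},\qquad o_a(f_j)=\gamma_j\ \text{ if }F(a)=0 .
$$
Moreover, $0\leq o_a(f_j)<0.51$ for all $a$ and all $j\leq 3$.

By \eqref{eq:normal}, the map $\beta\colon H\to\frac1\Delta\Z$ is onto, and its kernel consists of the quotients of forms. Choose $u\in H$ with $\beta(u)=1/\Delta$. Then $K=\kk(y,z,u)$ is a rational field, and it is a cyclic extension of $\kk(y,z,U)$ of degree $\Delta$. The normal ring
$$
\mathcal{R}=\kk(z/y)[y^{\pm1},u^{\pm1}]
$$
is graded by $\Lambda=H/\kk(z/y)^*\cong\Z^2$, and $H$ is the set of its nonzero homogeneous elements. Both $\beta$ and $w$ factor through the degree map $\deg\colon H\to\Lambda$, and together they determine the degree.

Let $\nu$ be a real valuation of $K$, trivial on $\kk$, and put $\mu=\min\{\nu(y),\nu(z)\}$. There are $a\in\PP^1$ and $\chi\geq 0$ such that $\nu(\ell_a)=\mu+\chi$ and $\nu(\ell_b)=\mu$ for all $b\neq a$. Hence
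\begin{equation}\label{eq:val}
\nu(g)=\beta(g)\nu(U)+q(g)\mu+o_a(g)\chi\qquad (g\in H).
\end{equation}

The next lemma expresses the self-similarity of $K$.

\begin{lemma}\label{lem:frame}
Put $Y=yU/F$, $Z=zU/F$ and $U'=F/U$. There is a frame $(Y,Z,U',f_1',f_2',f_3')$ of $K$ with the same group $H$ and the same graded ring $\mathcal{R}$. Its functions $\beta'$, $o_a'$, $w'$ are given by
\begin{equation}\label{eq:change}
\beta'=w-\lambda\beta,\qquad o_a'=o_a+\ord_a(F)\,\beta,\qquad w'=w/\lambda .
\end{equation}
\end{lemma}
\begin{proof}
We have $y=YU'$, $z=ZU'$ and $U=F(Y,Z)\,U'^{\,T-1}$, so $\kk(Y,Z,U')=\kk(y,z,U)$. Put $\xi=U/F$. Fix $i$, omit it from the notation, and read the index $s$ modulo $L$. Then
\begin{align*}
f^m&=\xi^{b}F^{c+b}\prod_sG_s^{2^s},\\
\Theta:=U'^{\,b}F(Y,Z)^c\prod_sG_{s+e}(Y,Z)^{2^s}&=\xi^{Tc-b+Mm}F^c\prod_sG_{s+e}^{2^s}.
\end{align*}
We have $(\rho-1)c\equiv b$ modulo $m$. Together with \eqref{eq:T}, this gives
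$$
Tc-b\equiv\kappa b,\qquad c\equiv\kappa(c+b),\qquad 2^s\equiv\kappa 2^{s+e}\pmod m .
$$
Therefore $\Theta=(f^\kappa h)^m$ for a Laurent monomial $h$ in $\xi$, $F$ and the $G_s$. Put $f'=f^\kappa h$. Then \eqref{eq:frame} holds for the new system, with the $G_s$ permuted cyclically. Since $\kappa$ is invertible modulo $m$, the new system gives the same group $H$, and so it generates $K$. As $Z/Y=z/y$, the graded ring is also the same.

It suffices to check \eqref{eq:change} on $\ell_b=\ell_b(Y,Z)U'$ and on $U=F(Y,Z)\,U'^{\,T-1}$. There it follows from the identities
$$
1+\omega=1/\lambda,\qquad T-1=\omega-\lambda,\qquad T+(T-1)\omega=\omega/\lambda .\qedhere
$$
\end{proof}

The following lemma is the reason for the shape of \eqref{eq:frame}. It says that there are very few elements of small weight, even if small poles are allowed.

\begin{lemma}\label{lem:sparse}
Let $g\in H$ satisfy $\beta(g)\geq-\theta$, $o_a(g)\geq-\theta$ for all $a$, and $w(g)\leq W_1+N^7$. Then $g$ is the product of a form and one of $1,f_1,f_2,f_3,U$.
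\end{lemma}
\begin{proof}
Write $g$ as in \eqref{eq:normal}, and put $\sigma_i=\sum_s\langle 2^sj_i/m_i\rangle$. We have $o_a(g)\geq\langle o_a(g)\rangle$ for all $a$. Summing over $a$, we obtain
\begin{equation}\label{eq:lower}
w(g)\geq\beta(g)\omega+T\Bigl\langle\sum_ij_i\gamma_i\Bigr\rangle+\sum_iM_i\sigma_i .
\end{equation}
If $\sigma_1+\sigma_2+\sigma_3\geq 2$, then $w(g)\geq 1.3\,T-2\theta T=1.2\,T$, which is too large. So, by Lemma \ref{lem:digits}, either all the $j_i$ vanish, or exactly one of them is nonzero and it is a power of $2$. In the first case, $R$ is a form and $l\in\{0,1\}$.

In the second case, omit the index $i$. We have $jb\equiv 2^s \pmod m$ for some $0\leq s<L$. Then $\beta(g)\equiv 2^s/m$ modulo $\Z$, so $\beta(g)\geq 2^s/m$. Let $0\leq s'<e$ be congruent to $s+1$ modulo $e$. Modulo $\rho-1$ we have $m\equiv -b$ and $2b\equiv 1$, so $(2^s+2^{s'}m)/(\rho-1)$ is an integer. Since $\rho-1$ is invertible modulo $m$ and $(\rho-1)jc\equiv 2^s$, this integer is congruent to $jc$ modulo $m$. Hence
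$$
\langle j\gamma\rangle=\frac{2^{s'}+2^s/m}{\rho-1},
$$
because the right side lies in $(0,0.84)$.

Recall that $w(f)=\beta_i\omega+T(1+\beta_i)/(\rho-1)+M\geq W_1-2N^6$. If $s\geq e$, then \eqref{eq:lower} gives $w(g)\geq w(f)+\beta_i\omega\geq w(f)+N^8$. If $s\leq e-2$, then $s'\geq 1$, and \eqref{eq:lower} gives $w(g)\geq w(f)+T/20$. Both contradict the hypothesis. So $s=e-1$, that is, $j=1$. The lower bounds for $\beta(g)$ and $o_a(g)$ now show that $l\geq 0$ and that $R$ is a form. The bound for $w(g)$ forces $l=0$.
\end{proof}

\subsection{Lower and upper bounds for the charts}

Fix a frame. For $1\leq n\leq 5$, put
$$
E_n=\Bigl\{\frac{f_j}{f_{n-1}}:\ n\leq j\leq 4\Bigr\}\cup\Bigl\{\frac{yU}{f_{n-1}},\ \frac{zU}{f_{n-1}}\Bigr\}.
$$
In particular, $E_5=\{Y,Z\}$. For $1\leq n\leq 4$, put $x_n=f_n/f_{n-1}$. Then
\begin{equation}\label{eq:E}
x_n^{-1}E_n=E_{n+1}\cup\{1\}.
\end{equation}
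For these $n$, the elements of $E_n$ have weights in $[W_n-W_{n+1},W_n]$.

\begin{definition}\label{def:B}
For $1\leq n\leq 4$, let $B_n\subset\mathcal{R}$ be the $\kk$-linear span of the elements $g\in H$ that satisfy the following inequalities, where $\tau=w(g)/W_n$:
\begin{enumerate}
\item[(i)] $\beta(g)\geq-\varepsilon\tau$;
\item[(ii)] $\beta(g)\leq(1-\beta_{n-1})\,w(g)/(W_n-\frac12)$;
\item[(iii)] $o_a(g)\geq-(o_a(f_{n-1})+\varepsilon)\tau$ whenever $F(a)\neq 0$;
\item[(iv)] $o_a(g)\geq-\gamma_{n-1}\beta(g)-\varepsilon\tau$ whenever $F(a)=0$.
\end{enumerate}
Let $B_5$ be the space $B_1$ of the frame given by Lemma \ref{lem:frame}.
\end{definition}

Each inequality has the form $\nu(g)\geq 0$, where $\nu$ is either a linear function of the degree, or the sum of $o_a$ and such a function. Taking the minimum over homogeneous components extends $\nu$ to a valuation of $K$. Thus $B_n$ is the intersection of $\mathcal{R}$ with a family of valuation rings. It is therefore a graded ring that is integrally closed in $K$, and its homogeneous elements satisfy (i)--(iv).

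Let $g\in B_n\cap H$, with $n\leq 4$. By (i) and (ii), $w(g)\geq 0$. If $w(g)=0$, then $\beta(g)=0$ and $o_a(g)\geq 0$ for all $a$, so $g$ is constant. We also have
\begin{equation}\label{eq:crude}
|\beta(g)|\leq 2\tau,\qquad o_a(g)\geq-\tau\quad\text{for all }a.
\end{equation}

\begin{lemma}\label{lem:low}
Let $1\leq n\leq 4$.
\begin{enumerate}
\item The ring $B_n$ contains $y$, $z$ and $E_n$, but it does not contain $U/f_{n-1}$.
\item If $g\in B_n\cap H$ and $w(g)\leq W_n+S_n$, then $g$ is a form, or a form times $f_j/f_{n-1}$ with $n\leq j\leq 4$, or a form of positive degree times $U/f_{n-1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The assertion is clear for $y$ and $z$. Let $g=f_j/f_{n-1}\in E_n$. Then $|\beta(g)|\leq 1/N$ and $\tau\geq 1-1/N$, which give (i) and (ii). Inequality (iii) follows from $o_a(g)\geq-o_a(f_{n-1})$, and (iv) follows from $o_a(g)=\gamma_j-\gamma_{n-1}\geq 1/15$.

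For the other two elements of $E_n$ we have $\tau=1$, $\beta(g)=1-\beta_{n-1}$ and $o_a(g)\geq-o_a(f_{n-1})$. These give (i)--(iv). The element $U/f_{n-1}$ has weight $W_n-1$, so it violates (ii).

(2) By \eqref{eq:scales} and (ii), we have $\tau\leq 1+1/N$ and $\beta(g)\leq 1+2/N$. Put $\tilde g=gf_{n-1}$. Then $\beta(\tilde g)\geq-2\varepsilon$ by (i). By (iii) and (iv),
\begin{align*}
o_a(\tilde g)&\geq(1-\tau)o_a(f_{n-1})-\varepsilon\tau\geq-2\varepsilon&&\text{if }F(a)\neq 0,\\
o_a(\tilde g)&\geq(1-\beta(g))\gamma_{n-1}-\varepsilon\tau\geq-2\varepsilon&&\text{if }F(a)=0 .
\end{align*}
Moreover, $w(\tilde g)=w(g)+W_1-W_n\leq W_1+N^7$. By Lemma \ref{lem:sparse}, there is a form $R$ such that $\tilde g=RU$, or $\tilde g=Rf_j$ with $0\leq j\leq 3$. In the first case, $\deg R\geq 1$ by (1). In the second case, we are done if $j\geq n-1$.

Suppose that $j<n-1$. Then $\beta(g)\leq 1/N$. For every zero $a$ of $F$, (iv) and \eqref{eq:gamma} give
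$$
\ord_aR=o_a(g)+\gamma_{n-1}-\gamma_j\geq\frac1{15}-\frac1N-2\varepsilon>0 .
$$
So $F$ divides $R$, and $w(\tilde g)\geq T+w(f_j)$. This forces $j=0$. Hence $g$ is a form times $f_4/f_{n-1}$.
\end{proof}

By \eqref{eq:char}, the integer $\Delta\beta(x_n)$ is nonzero in $\kk$. For every $g\in H$, the element $g^{\Delta\beta(x_n)}x_n^{-\Delta\beta(g)}$ is a quotient of forms. Hence $(y,z,x_n)$ is a separating transcendence basis of $K$. Denote the corresponding partial derivatives by $\partial_y,\partial_z,\partial_x$. Logarithmic differentiation gives
\begin{equation}\label{eq:dx}
\partial_xg=\frac{\beta(g)}{\beta(x_n)}\cdot\frac{g}{x_n}.
\end{equation}
It also shows that $\partial_yg/g$ and $\partial_zg/g$ are $\kk$-linear combinations of the $1/\ell_a$. So, if $h\in\{\partial_yg,\partial_zg\}$ is nonzero, then $h\in H$ and
\begin{equation}\label{eq:dy}
\beta(h)=\beta(g),\qquad w(h)=w(g)-1,\qquad o_a(h)\geq o_a(g)-1 .
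\end{equation}

\begin{proposition}\label{prop:upper}
Let $1\leq n\leq 4$ and $g\in B_n$. Then $g$ and its three partial derivatives with respect to $(y,z,x_n)$ belong to $B_{n+1}$.
\end{proposition}
\begin{proof}
Let us call $h\in H$ {\bf negligible} if
$$
|\beta(h)|\leq 8w(h)/S_n\quad\text{and}\quad o_a(h)\geq-8w(h)/S_n\ \text{ for all }a.
$$

\begin{claim}\label{claim:negl}
The ring $B_{n+1}$ contains $y$, $z$, $E_{n+1}$ and all negligible elements.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:negl}]
Let $h$ be negligible. Suppose first that $n\leq 3$. Then $y,z,E_{n+1}$ are covered by Lemma \ref{lem:low}. By \eqref{eq:scales},
$$
\frac{8w(h)}{S_n}\leq\frac{16}{N}\cdot\frac{w(h)}{W_{n+1}}\leq\frac{\varepsilon}{2}\cdot\frac{w(h)}{W_{n+1}},
$$
and this gives (i)--(iv) for $B_{n+1}$.

Suppose now that $n=4$. By Lemma \ref{lem:low} for the new frame, $B_5$ contains $Y$, $Z$, $YU'=y$ and $ZU'=z$. Since $w'/W_1=w$, the inequalities that define $B_5$ are
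$$
-\varepsilon w\leq\beta'\leq\frac{w}{1-\lambda/2},\qquad o_a'\geq-\varepsilon w .
$$
We have $S_4=N$. So \eqref{eq:change} gives $0\leq\beta'(h)\leq(1+8\lambda/N)w(h)$ and $o_a'(h)\geq-16w(h)/N$. Hence $h\in B_5$.
\end{proof}

We may assume that $g\in H$. If $g$ is a form, then $g$ and its derivatives lie in $\kk[y,z]\subset B_{n+1}$. Suppose that $g$ is not a form. Then $\tau=w(g)/W_n\geq 1/2$ by Lemma \ref{lem:low}(2). Let $h$ be a nonzero element among $g,\partial_yg,\partial_zg,\partial_xg$. Note that $|\beta(x_n)|\leq 1$ and $o_a(x_n)\leq 1$. So \eqref{eq:crude}, \eqref{eq:dx} and \eqref{eq:dy} give
$$
|\beta(h)|\leq 4\tau,\qquad o_a(h)\geq-4\tau .
$$
Thus $h$ is negligible as soon as $w(h)\geq\tau S_n/2$.

This inequality holds for $g$, $\partial_yg$ and $\partial_zg$, whose weights are at least $w(g)-1\geq\tau W_n/2$. It holds for $\partial_xg$ if $w(g)\geq W_n+S_n$, because then
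$$
w(\partial_xg)\geq w(g)-W_n\geq w(g)\frac{S_n}{W_n+S_n}\geq\frac{\tau S_n}{2}.
$$
Finally, if $w(g)<W_n+S_n$, then $g$ lies in the $\kk[y,z]$-module generated by $E_n$, by Lemma \ref{lem:low}(2). In that case $\partial_xg\in\kk[y,z][E_{n+1}]$ by \eqref{eq:E} and \eqref{eq:dx}. Claim \ref{claim:negl} completes the proof.
\end{proof}

We will obtain the elements of $E_{n+1}$ by differentiating those of $E_n$, with one exception: $F/f_1$ does not arise in this way, since $\partial_xF=0$. The normalisation supplies it.

\begin{lemma}\label{lem:integral}
\begin{enumerate}
\item If $g\in H$ satisfies $o_a(g)\geq 0$ for all $a$ and $0\leq\beta(g)\leq q(g)$, then $g$ is integral over $\kk[y,z,yU,zU]$. In particular, this holds for all $g\in E_1$.
\item The element $F/f_1$ is integral over $\kk[y,z,f_2/f_1,f_3/f_1]$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The element $g^\Delta$ is the product of $U^{\Delta\beta(g)}$ and a form of degree at least $\Delta\beta(g)$.

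(2) Let $\nu$ be a real valuation of $K$ that is nonnegative on this ring, and let $\mu\geq 0$, $\chi\geq 0$ and $a$ be as in \eqref{eq:val}. We must show that $\nu(F/f_1)\geq 0$. Choose $j\in\{2,3\}$ such that no $G_{j,s}$ vanishes at $a$. Put $r=\beta_1/(\beta_1-\beta_j)\in(1,2)$, so that $\beta(F/f_1)=r\beta(f_j/f_1)$. By \eqref{eq:val},
\begin{align*}
\nu(F/f_1)-r\nu(f_j/f_1)={}&\bigl(w(F/f_1)-r\,w(f_j/f_1)\bigr)\mu\\
&+\bigl(o_a(F)-r\,o_a(f_j)+(r-1)o_a(f_1)\bigr)\chi .
\end{align*}
The coefficient of $\chi$ is nonnegative, because $o_a(f_j)=\gamma_jo_a(F)$ and $r\gamma_j<1$. The coefficient of $\mu$ is nonnegative as well. Indeed, by \eqref{eq:beta},
$$
\frac{w(F/f_1)}{r}=(W_2-\lambda)\Bigl(1-\frac{\beta_j}{\beta_1}\Bigr)\geq W_2-1-\frac{N^2}{2}\geq W_2-W_{j+1}=w(f_j/f_1).
$$
Hence $\nu(F/f_1)\geq r\nu(f_j/f_1)\geq 0$.
\end{proof}

\subsection{The conjecture in dimension three}

\begin{definition}
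Let $1\leq n\leq 4$. A graded subalgebra $A\subset\mathcal{R}$ is {\bf of type $n$} for a given frame if it is finitely generated and normal, has fraction field $K$, and satisfies
$$
\kk[y,z][E_n]\subset A\subset B_n .
$$
\end{definition}

The elements of positive weight in such an algebra generate a maximal ideal. We call the corresponding point of $\Spec A$ the {\bf vertex}.

\begin{theorem}\label{thm:main}
Let $\kk$ be an algebraically closed field of characteristic different from $2$ and $3$. There is a normal affine threefold $X$ over $\kk$ such that $\NN^{\,r}(X)$ is singular for every $r\geq 0$.
\end{theorem}
\begin{proof}
Let $A_0$ be the integral closure of $\kk[y,z,yU,zU]$ in $K$, and let $X=\Spec A_0$. The integral closure in $K$ of a finitely generated graded subalgebra of $\mathcal{R}$ is again a finitely generated graded subalgebra of $\mathcal{R}$. So $A_0$ is of type $1$, by Lemmas \ref{lem:low}(1) and \ref{lem:integral}(1). The theorem follows by induction from the two claims below.

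\begin{claim}\label{claim:step}
Let $A$ be of type $n$. Then $\NN(\Spec A)$ has an open subset $\Spec A'$, where $A'$ is of type $n+1$ if $n\leq 3$, and of type $1$ for the frame of Lemma \ref{lem:frame} if $n=4$. The vertex of $\Spec A'$ lies over the vertex of $\Spec A$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:step}]
Let $A'$ be the normalisation of the algebra generated by $A$ and its partial derivatives with respect to $(y,z,x_n)$. By Lemma \ref{lem:chart}, $\Spec A'$ is open in $\NN(\Spec A)$. The algebra $A'$ is graded by \eqref{eq:dx} and \eqref{eq:dy}. It is contained in $B_{n+1}$, by Proposition \ref{prop:upper} and because $B_{n+1}$ is integrally closed in $K$.

By \eqref{eq:char}, $\beta(g)$ is nonzero in $\kk$ for all $g\in E_n$, except when $n=1$ and $g=F$. So \eqref{eq:E} and \eqref{eq:dx} show that $A'$ contains $E_{n+1}$, except possibly for $F/f_1$ when $n=1$. That element lies in $A'$ by Lemma \ref{lem:integral}(2). This proves the claim for $n\leq 3$.

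If $n=4$, then $A'$ contains $Y$, $Z$, $YU'=y$ and $ZU'=z$. By Lemma \ref{lem:integral}(1), it contains the set $E_1$ of the new frame. The assertion on the vertices holds because $A\subset A'$ and $w'$ is a positive multiple of $w$.
\end{proof}

\begin{claim}\label{claim:ufd}
An algebra $A$ of type $n$ is not factorial, and $\Spec A$ is singular at its vertex.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:ufd}]
By Lemma \ref{lem:low}(2), the least positive weight in $A$ is $w(y)=1$. So $y$ is irreducible. We have
$$
y\cdot\frac{zU}{f_{n-1}}=z\cdot\frac{yU}{f_{n-1}},
$$
and neither $z/y$ nor $U/f_{n-1}$ lies in $A$. Hence $y$ is not prime, and $A$ is not factorial. A positively graded algebra that is regular at its vertex is a polynomial ring, so the vertex is singular.
\end{proof}
This completes the proof of Theorem \ref{thm:main}.
\end{proof}

Taking products of $X$ with affine spaces and using \cite{Spivakovsky}, we obtain the following.

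\begin{corollary}\label{cor:dim}
Conjecture \ref{conj} holds for all complex varieties of dimension $d$ if and only if $d\leq 2$.
\end{corollary}

\subsection{The singularities that persist}

\begin{proposition}\label{prop:top}
Let $\kk=\C$, let $A$ be of type $n$, and let $V=\Spec A\times\C^{d-3}$ with $d\geq 3$. Let $o\in V$ be the pair formed by the vertex and the origin. Then $V$ is not a topological manifold near $o$, and $o$ is not a rational singularity.
\end{proposition}
\begin{proof}
Approximating $w$ by a rational linear function on $\Lambda$, we obtain a $\C^*$-action with positive weights that contracts $V$ to $o$. Suppose that $V$ is a topological manifold near $o$. Then $V$ is a contractible manifold, and Poincar\'e duality gives $H^{BM}_{2d-2}(V,\Z)\cong H^2(V,\Z)=0$. Since $V$ is normal, its singular locus has real dimension at most $2d-4$. The long exact sequence in Borel--Moore homology therefore gives
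$$
H^2(V_{\rm reg},\Z)\cong H^{BM}_{2d-2}(V_{\rm reg},\Z)=0 .
$$
Let $\overline V$ be a smooth projective compactification of $V_{\rm reg}$. The vanishing above implies that $H^2(\overline V,\Z)$ is generated by the classes of boundary divisors. Since $\overline V$ is a rational variety, $\Pic(\overline V)=H^2(\overline V,\Z)$. Hence $\Pic(V_{\rm reg})=0$, and $A$ is factorial. This contradicts Claim \ref{claim:ufd}.

For the second assertion, we may assume that $d=3$. By \cite{AH}, we have $A_m\cong H^0(\PP^1,\lfloor\mathcal{D}(m)\rfloor)$ for all $m\in\Lambda$ in the cone spanned by the degrees of $A$. Here $\mathcal{D}(m)$ is a $\mathbb{Q}$-divisor, and $\mathcal{D}(m+m')\geq\mathcal{D}(m)+\mathcal{D}(m')$. By \cite[Proposition 5.1]{LS}, $V$ has rational singularities if and only if $\lfloor\mathcal{D}(m)\rfloor$ has degree at least $-1$ for all such $m$.

Choose $m\in\Lambda$ with $1/4\leq\beta(m)\leq 1/2$ and $W_n-2\leq w(m)<W_n-1$. It lies in the cone spanned by $m'=\deg y$ and $\deg(yU/f_{n-1})$. By Lemma \ref{lem:low}(2), $A_{m+m'}=0$, so $\lfloor\mathcal{D}(m+m')\rfloor$ has negative degree. Since $y,z\in A_{m'}$, the divisor $\lfloor\mathcal{D}(m')\rfloor$ has positive degree. Hence $\lfloor\mathcal{D}(m)\rfloor$ has degree at most $-2$. The non-rational locus is thus nonempty. It is closed and $\C^*$-invariant, so it contains $o$.
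\end{proof}

In particular, for the complex threefold $X$ of Theorem \ref{thm:main}, no $\NN^{\,r}(X)$ is a topological manifold, a Lipschitz manifold or a $C^1$ manifold.

\subsection{Isolated hypersurface singularities}

\begin{theorem}\label{thm:hyp}
For every $d\geq 3$ there is an algebraic hypersurface $X\subset\C^{d+1}$ with exactly one singular point and with the following property. For every $r\geq 1$, the variety $\NN^{\,r}(X)$ has a point that is not a rational singularity and near which it is not a topological manifold.
\end{theorem}
\begin{proof}
We first construct a hypersurface $V\subset\C^4$ such that $\NN(V)$ has a chart of type $1$, and then we perturb it. In this proof, $x_1,x_2,\dots$ denote new coordinates. The ring $A_0$ is the one in the proof of Theorem \ref{thm:main}.

Choose forms $R$ and $Q$ of degrees $\Delta+1$ and $q_0$ such that $RQF$ is square-free, $q_0$ is coprime to $\Delta$, and $q_0\geq\Delta\omega+\Delta W_1/\varepsilon$. Put
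$$
g=U^\Delta R,\qquad h=U^{-\Delta}Q .
$$
The degree of $h$ is primitive in $\Lambda$. Indeed, a prime that divides it divides $\Delta\beta(h)=-\Delta^2$. It therefore divides $\Delta$, and hence $q_0\deg y$, which is impossible. So there is $v_0\in H$ such that $\deg h$ and $\deg v_0$ form a basis of $\Lambda$.

Let $\Sigma\subset\PP^1$ be a finite set that contains the zeros of $yzRQF$ and all $a$ with $o_a(v_0)\neq 0$. Put $v_1=U\prod_{a\in\Sigma}\ell_a$. By Lemma \ref{lem:integral}(1),
\begin{equation}\label{eq:interior}
\text{if $f\in H$ and $o_a(f)=0$ for all $a\notin\Sigma$, then $fv_1^j\in A_0$ for all large $j$.}
\end{equation}
The degrees of $h$ and $g/y$ generate a sublattice of finite index in $\Lambda$. Let $j$ be a large multiple of this index, and put
$$
v=v_0v_1^j,\qquad x_1=yv/g,\qquad x_2=zv/g,\qquad x_3=v/h .
$$
These four elements lie in $v_1A_0$, by \eqref{eq:interior}. The field they generate contains $z/y$, $v$, $h$ and $g/y$, so it is $K$. Thus $\C[x_1,x_2,x_3,v]$ is the coordinate ring of an irreducible hypersurface $V=\{\Phi=0\}\subset\C^4$ with function field $K$.

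Define rational numbers $\alpha_1$, $\alpha_2$ and $k_a$ by
$$
\beta(v)=\Delta(\alpha_2-\alpha_1),\qquad q(v)=q_0\alpha_1+\Delta\alpha_2,\qquad k_a=\alpha_1o_a(h)+\alpha_2o_a(g)-o_a(v).
$$
Then $\sum_ak_a=\alpha_2$, and $k_a=0$ for $a\notin\Sigma$. As $j\to\infty$, we have $\alpha_1/j\to(\#\Sigma-1)/(q_0+\Delta)>1$, while $\alpha_2>\alpha_1$ and $o_a(v)/j\to 1$ for $a\in\Sigma$. So, for large $j$, we have $\alpha_1,\alpha_2>1$ and $k_a\neq 0$ for all $a\in\Sigma$.

After raising both sides to a suitable power, and up to a constant factor, we have $v=h^{\alpha_1}g^{\alpha_2}\prod_a\ell_a^{-k_a}$. In the same sense, with $\alpha=\alpha_1+\alpha_2-1$, this reads
\begin{equation}\label{eq:V}
v^{\alpha}=x_3^{\alpha_1}\prod_{a\in\Sigma}\ell_a(x_1,x_2)^{k_a}.
\end{equation}
Consequently, the derivatives $p_i=\partial v/\partial x_i$ are
$$
p_1=\frac g\alpha\sum_{a\in\Sigma}k_a\frac{\partial\ell_a/\partial y}{\ell_a(y,z)},\qquad
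p_2=\frac g\alpha\sum_{a\in\Sigma}k_a\frac{\partial\ell_a/\partial z}{\ell_a(y,z)},\qquad
p_3=\frac{\alpha_1}{\alpha}h .
$$
Let $D=\C[V][p_1,p_2,p_3]$, and let $A$ be its normalisation.

\begin{claim}\label{claim:entry}
The algebra $A$ contains $A_0$ and is of type $1$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:entry}]
The elements $x_i$ and $v$ lie in $A_0\subset B_1$. The element $h$ has $\beta=-\Delta$, $\tau\geq\Delta/\varepsilon$ and $o_a\geq 0$. The elements $p_1$ and $p_2$ have $\beta=\tau=\Delta$ and $o_a\geq-1$. So all of them lie in $B_1$, and $A\subset B_1$.

Let $\nu$ be a real valuation of $K$ that is nonnegative on $D$, and let $\mu,\chi,a$ be as in \eqref{eq:val}. Since $yp_1+zp_2=\alpha_2g/\alpha$, we have $\nu(g)\geq\mu$. If $a\in\Sigma$ and $\chi>0$, then one of $p_1,p_2$ has value $\nu(g)-\mu-\chi$, so $\nu(g)\geq\mu+\chi$. Now
$$
\nu(g)=\Delta(\nu(U)+\mu)+\mu+\chi\ord_aR,
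$$
and $RQ$ is square-free with all its zeros in $\Sigma$. So, in all cases,
$$
\Delta(\nu(U)+\mu)\geq\chi\ord_aQ\geq 0 .
$$
It follows that
$$
0\leq\nu(h)=-\Delta(\nu(U)+\mu)+(q_0+\Delta)\mu+\chi\ord_aQ\leq(q_0+\Delta)\mu .
$$
Thus $\mu\geq 0$ and $\nu(U)+\mu\geq 0$. This shows that $y,z,yU,zU\in A$, and hence $A_0\subset A$.
\end{proof}

\begin{claim}\label{claim:support}
On $\Spec D$, the functions $x_1,x_2,x_3,v$ vanish wherever $\Phi_v$ vanishes.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:support}]
It suffices to prove this on $\Spec A$. By \eqref{eq:V}, $\Phi_v$ has no zero where the function $f=vx_3\prod_{a\in\Sigma}\ell_a(x_1,x_2)$ is nonzero. By \eqref{eq:interior}, $f$ divides a power of $v_1$ in $A_0$. So $v_1$ vanishes wherever $\Phi_v$ does. Finally, $x_1,x_2,x_3,v\in v_1A_0$.
\end{proof}

If $d>3$, take new variables $t=(t_4,\dots,t_d)$ and put
$$
x_i=x_3t_i\quad(4\leq i\leq d),\qquad v^*=v+x_3\sum_it_i^2=v+\frac1{x_3}\sum_{i\geq 4}x_i^2 .
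$$
Replace $V$ by the hypersurface of $\C^{d+1}$ parametrised by $(x_1,\dots,x_d,v^*)$. The derivatives of $v^*$ are $p_1$, $p_2$, $p_3-\sum_it_i^2$ and the $2t_i$. So $D$ and $A$ are replaced by $D[t]$ and $A[t]$. The proof of Claim \ref{claim:support} still applies: the new hypersurface is \'etale over $\C^d$ where $f\neq 0$, and all the new coordinates lie in $v_1A_0[t]$. We keep the notation $v$ and $\Phi$ for the last coordinate and the equation.

By Claim \ref{claim:support} and the Nullstellensatz, the hypotheses of Lemma \ref{lem:perturb} hold for some $l$. Let $\Psi$ be a general linear combination of the $(2l+3)$-th powers of the coordinates, and put $X=\{\Phi+\Psi=0\}$. By Bertini's theorem, $\Phi+\Psi$ is reduced and $X$ is smooth outside the origin.

By Lemma \ref{lem:perturb}, the completion of $D[t]$ is a quotient of a completed local ring of $\mathcal{N}(X)$. It is a domain of dimension $d$, and its normalisation is the completed local ring of $\Spec A[t]$ at the point $o$ of Proposition \ref{prop:top}. So it is the quotient by a minimal prime. Since normalisation commutes with completion, $\NN(X)$ has a point $o'$ whose completed local ring is isomorphic to that of $\Spec A[t]$ at $o$.

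By Artin's approximation theorem \cite[Corollary 2.6]{Artin}, two pointed complex varieties with isomorphic completed local rings have a common \'etale neighbourhood. Apply this to $o$ and $o'$, and then apply Claim \ref{claim:step} repeatedly. For every $r\geq 1$, we find a point of $\NN^{\,r}(X)$ whose analytic germ is one of those in Proposition \ref{prop:top}. In particular, $X$ is singular at the origin, and the theorem follows.
\end{proof}

\begin{remark}
The threefolds of type $n$ are not toric, since they do not have rational singularities. So Theorem \ref{thm:main} is consistent with the computations in \cite{CDLLcomp}, and it does not decide Conjecture \ref{conj} for toric threefolds. Characteristics $2$ and $3$ are excluded only because \eqref{eq:char} requires five distinct elements of the prime field.
\end{remark}

\end{document}
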